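\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}

\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\Ev{{\mathcal E}}
\def\Good{{\mathcal G}}
\def\Tr{{\mathcal T}}
\def\Net{{\mathcal N}}
\def\concf{{\mathcal Q}}
\def\dist{{\rm d}}
\def\Id{{\rm Id}}
\def\tr{\mathop{\rm tr}}
\def\ind{{\bf 1}}

\begin{document}

\title{The smallest singular value of random matrices of arbitrary dimensions
with no moment assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\beta>0$ we find $u,v>0$ such that the following holds for all
$N\ge n\ge 1$. If $A$ is an $N\times n$ matrix with i.i.d.\ entries,
$\sup_{\lambda}\P\{|a_{11}-\lambda|\le 1\}\le 1-\beta$, and $B$ is any non-random matrix, then
$$\P\bigl\{s_n(A+B)\le u(\sqrt N-\sqrt{n-1})\bigr\}\le \exp\bigl(-v(N-n+1)\bigr).$$
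This removes the restriction on the aspect ratio from a theorem of K.~Tikhomirov and
includes square matrices. Up to the values of $u$ and $v$, both the threshold and the
probability are best possible, even for $B=0$.
\end{abstract}

\section{Introduction}

A basic question of non-asymptotic random matrix theory is how little one needs to know
about the entries of a matrix in order to bound its smallest singular value from below.
For an $N\times n$ matrix $A$ with $N\ge n$, we write $s_1(A)\ge\dots\ge s_n(A)$ for the
singular values, so that $s_n(A)=\min_{x\in S^{n-1}}\|Ax\|$.

Following the work \cite{LPRT} on tall matrices, M.~Rudelson and R.~Vershynin
\cite{RV_SQUARE,RV_RECT} proved that for i.i.d.\ centered subgaussian entries of unit variance,
\begin{equation}\label{RV}
\P\bigl\{s_n(A)\le t(\sqrt N-\sqrt{n-1})\bigr\}\le (Ct)^{N-n+1}+e^{-cN},\quad t>0.
\end{equation}
The subgaussian hypothesis was later relaxed in \cite{RT,LTV} for square matrices and in
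\cite{L,DF} for all dimensions. In particular, M.~Dabagia and M.~Fernandez \cite{DF} obtained
\eqref{RV} for independent centered entries of unit variance with a bounded moment of order
greater than two. All these results require control of second moments.

A parallel line of research concerns $A+B$ for a non-random matrix $B$. For square matrices,
bounds of the optimal order $n^{-1/2}$ which are uniform in $B$ are known for Gaussian entries
\cite{SST} (see also \cite{HSW}) and for a class of continuous distributions with rapidly
decaying densities \cite{T_DIST}. The estimates for discrete entries in \cite{TV,JSS} restrict
the singular values of $B$; intermediate singular values under arbitrary shifts were considered
in \cite{Ng}.

The work closest to ours is that of K.~Tikhomirov \cite{T}. Its only hypothesis on the i.i.d.\
entries is a bound on the L\'evy concentration function
$$\concf(\xi,\alpha)=\sup_{\lambda\in\R}\P\{|\xi-\lambda|\le\alpha\}.$$
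Namely, if $\concf(a_{11},\alpha)\le 1-\beta$, $\delta>1$ and $N\ge\max(N_0,\delta n)$, then
$\P\{s_n(A+B)\le\alpha u\sqrt N\}\le e^{-vN}$ for every $B$, with $u,v,N_0$ depending on
$\beta$ and $\delta$. Y.~Han \cite{Han} raised the threshold for entries with stable-like tails,
again for $N\ge\delta n$. To our knowledge, the right estimate without moment assumptions has
not been known when $N/n$ is close to one. Our main result gives it in all dimensions.

\begin{theor}\label{main}
For every $\beta\in(0,1)$ there are $u,v>0$ depending only on $\beta$ such that the following
holds. Let $N\ge n\ge 1$, and let $A=(a_{ij})$ be an $N\times n$ matrix with i.i.d.\ entries
satisfying $\concf(a_{11},\alpha)\le 1-\beta$ for some $\alpha>0$. Then for every non-random
$N\times n$ matrix $B$,
$$\P\bigl\{s_n(A+B)\le \alpha u(\sqrt N-\sqrt{n-1})\bigr\}\le\exp\bigl(-v(N-n+1)\bigr).$$
If $N-n+1\ge C\beta^{-1}\ln(2/\beta)$, one can take $u=v=c\beta$. Here $c,C>0$ are universal.
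\end{theor}

For $N\ge\delta n$ we recover the theorem of \cite{T}, with the optimal dependence on $\delta$.
At the other end of the range, the theorem says that any square matrix perturbed by, say,
random signs has smallest singular value at least $cn^{-1/2}$ with probability bounded away
from zero. When $N-n$ exceeds a multiple of $\ln n$, identical distribution is not needed
either (a shift is then a part of the entries):

\begin{theor}\label{indep}
Let $N\ge n\ge1$, $\alpha>0$, $\beta\in(0,1)$, and let $A$ be an $N\times n$ matrix with
independent entries satisfying $\concf(a_{ij},\alpha)\le 1-\beta$. Then, for a universal $c>0$,
$$\P\bigl\{s_n(A)\le c\alpha\beta(\sqrt N-\sqrt{n-1})\bigr\}\le 2n\exp\bigl(-c\beta(N-n+1)\bigr).$$
\end{theor}

We do not know whether the factor $n$ can be removed here, and we do not claim that the
dependence of the thresholds on $\beta$ is optimal.

The threshold $\sqrt N-\sqrt{n-1}$ is the true order of $s_n$ for Gaussian matrices
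(see \cite{RV_RECT}, and \cite{FP} for upper bounds). Examples of Rudelson (see \cite{JSS}) and
of Tao and Vu \cite{TV} show that a large shift can make a square matrix nearly singular with
constant probability. Heavy tails alone have the same effect in all dimensions. Thus the
probability in Theorem~\ref{main} is optimal, and \eqref{RV} is false under a concentration
hypothesis only:

\begin{prop}\label{sharp}
For any $N\ge n$, $\beta\in(0,1/2]$ and $t>0$ there is an $N\times n$ matrix $A$ with i.i.d.\
entries such that $\concf(a_{11},1)\le1-\beta$ and $\P\{s_n(A)\le t\}\ge\frac12(1-\beta)^{N-n+1}$.
\end{prop}
\begin{proof}
Let $Y_{ij}$ be independent and uniform on $(0,1)$, and put
$a_{ij}=\exp(L^{Y_{ij}})\ind\{Y_{ij}>1-\beta\}$. The concentration condition holds for large $L$.
Select $n$ positions greedily, each time taking the largest $Y_{ij}$ in the rows and columns not
yet used. Given the first $n-1$ steps, the remaining $N-n+1$ variables are independent and
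uniform on an interval $(0,y)$ with $y\le 1$. So with probability at least $(1-\beta)^{N-n+1}$
the last selected entry of $A$ is zero. Fix such an outcome, with distinct $Y_{ij}$.

Let $\pi$ be the matching formed by the $r<n$ non-zero selected entries, and $\Pi$ their
product. If $\pi'$ is another matching of non-zero entries, the largest entry of
$\pi\triangle\pi'$ belongs to $\pi$, so the product over $\pi'$ is $o(\Pi)$ as $L\to\infty$.
Hence some $r\times r$ minor has modulus $(1+o(1))\Pi$, while all $n\times n$ minors are
$o(\Pi)$. Therefore $s_1\cdots s_r\ge\Pi/2$ and $s_1\cdots s_n=o(\Pi)$, which forces $s_n\to0$.
It remains to take $L$ large.
\end{proof}

The proof of Theorem~\ref{main} has two main components. The first is a net argument for a
block of columns, which we combine with the ``invertibility via distance'' of \cite{RV_RECT}.
From \cite{T} we take the idea of approximating only some coordinates of a vector and factoring
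out the span of everything that cannot be controlled; coverings by coordinate parallelepipeds
were used in \cite{RT,L}. The second component is a resampling argument showing that almost null
vectors are spread. It is related in spirit to the study of correlations between distances in
\cite{T_DIST}, but needs neither densities nor tail bounds. An outline is given at the end of
the next section.

\section{Preliminaries}

Everywhere below $d=N-n+1$, so that $\sqrt N-\sqrt{n-1}\le d/\sqrt N$. The letters $c,C$ denote
positive universal constants which may change from line to line; a constant indexed by the number
of a statement is fixed in that statement. We write $\|\cdot\|$ for the Euclidean and operator
norms, $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm, $\dist$ for the Euclidean distance,
$\preceq$ for the semidefinite order, and $S+\lambda$ for $S+\lambda\Id$. The vector $x_J$ is
obtained from $x$ by setting the coordinates outside $J$ to zero. The symbol $\varepsilon$ is
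reserved for a vector of independent symmetric signs.

We use two concentration inequalities.

\begin{theor}[{\cite[Theorem~2.1]{RV_HW}}]\label{HW}
If $V$ is a non-random matrix with $\|V\|\le1$, then
$\P\{|\,\|V\varepsilon\|-\|V\|_{HS}|>t\}\le2\exp(-ct^2)$ for all $t>0$.
\end{theor}

Applying this to $V/\|V\|_{HS}$, we get for every $V$
\begin{equation}\label{khin}
\Exp\|V\varepsilon\|^8\le C\|V\|_{HS}^8.
\end{equation}
We will also apply it to the contraction $\widehat V=(\Id+VV^T)^{-1/2}V$. Note that
$\|\widehat Vx\|\le\|Vx\|$ for all $x$, and $\|\widehat V\|_{HS}^2=\sum_i s_i(V)^2/(1+s_i(V)^2)$.

\begin{theor}[\cite{BLM}]\label{selfb}
Let $Z\ge0$ be a function of finitely many independent random variables, and let $Z_i$ be a
function of all of them except the $i$-th. If $0\le Z-Z_i\le1$ for all $i$ and
$\sum_i(Z-Z_i)\le Z$, then $\P\{Z\le\Exp Z/2\}\le\exp(-\Exp Z/8)$.
\end{theor}

This covers sums of independent variables with values in $[0,1]$. The next small ball estimate
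collects the contributions of all scales of a distribution. Symmetrization followed by
Theorem~\ref{HW} is used for subgaussian variables in \cite{JSS}.

\begin{lemma}\label{smallball}
Let $S$ be a positive definite $N\times N$ matrix, $I\subset\{1,\dots,N\}$ and
$X=x+\sum_{i\in I}\xi_ie_i$, where $x$ is non-random and $\xi_i$ are i.i.d. Let $\sigma$ be the
modulus of the difference of two independent copies of $\xi_i$. Then
$$\P\{\langle S^{-1}X,X\rangle\le1\}\le Ce^{-c\Gamma_0},\quad\mbox{where }\
\Gamma_0=\Exp\sum_{i\in I}\sigma^2\bigl((S+\sigma^2)^{-1}\bigr)_{ii}.$$
\end{lemma}
\begin{proof}
The difference of two independent copies of $X$ is distributed as $\Sigma\varepsilon$, where
$\Sigma={\rm diag}(\sigma_i)$ is independent of $\varepsilon$, the $\sigma_i$ ($i\in I$) are
independent copies of $\sigma$, and the other $\sigma_i$ vanish. The square of our probability is
thus at most $\P\{\|V\varepsilon\|\le2\}$ with $V=S^{-1/2}\Sigma$. Put
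$$Z=\|\widehat V\|_{HS}^2=\tr\Sigma^2(S+\Sigma^2)^{-1}=N-\tr S(S+\Sigma^2)^{-1}.$$
Let $Z_i$ and $H_i$ be the values of $Z$ and $(S+\Sigma^2)^{-1}$ when $\sigma_i$ is replaced by
zero, and let $g_i=(H_i)_{ii}$. By the Sherman--Morrison formula and $H_iSH_i\preceq H_i$,
$$Z=\sum_{i\in I}\frac{\sigma_i^2g_i}{1+\sigma_i^2g_i},\qquad
0\le Z-Z_i=\frac{\sigma_i^2(H_iSH_i)_{ii}}{1+\sigma_i^2g_i}\le\frac{\sigma_i^2g_i}{1+\sigma_i^2g_i},$$
so Theorem~\ref{selfb} applies. Take $\sigma$ independent of $\Sigma$. Since $g_i$ does not
depend on $\sigma_i$,
$$\Exp Z=\Exp\sum_{i\in I}\frac{\sigma^2g_i}{1+\sigma^2g_i}
\ge\Exp\sum_{i\in I}\sigma^2\bigl((S+\sigma^2+\Sigma^2)^{-1}\bigr)_{ii}.$$
The matrix $E=(S+\sigma^2)^{-1}-(S+\sigma^2+\Sigma^2)^{-1}$ is positive semidefinite, and
$$\sigma^2\tr E\le\tr(S+\sigma^2)E=\tr\Sigma^2(S+\sigma^2+\Sigma^2)^{-1}\le Z.$$
Consequently $\Exp Z\ge\Gamma_0-\Exp Z$, and $Z\ge\Gamma_0/4$ outside an event of probability
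at most $e^{-\Gamma_0/16}$. Theorem~\ref{HW}, applied to $\widehat V$ given $\Sigma$, completes the proof.
\end{proof}

Let $M$ be an $N\times n$ matrix with columns $X_1,\dots,X_n$, and let $G_j=MM^T-X_jX_j^T$.
For $\lambda>0$ define the {\it weights} of the rows and columns and an auxiliary matrix by
$$p_i(\lambda)=\lambda\bigl((MM^T+\lambda)^{-1}\bigr)_{ii},\quad
q_j(\lambda)=\lambda\bigl((M^TM+\lambda)^{-1}\bigr)_{jj},\quad
K^j(\lambda)=\lambda(G_j+\lambda)^{-1}.$$
They are continuous and non-decreasing in $\lambda$, and $\sum_ip_i(\lambda)=\sum_jq_j(\lambda)+N-n$.
By convention they equal $0$ at $\lambda=0$, and $1,1,\Id$ at $\lambda=\infty$.
The matrix $K^j$ does not depend on $X_j$. The Schur complement formula gives
\begin{equation}\label{schur}
1/q_j(\lambda)=1+\langle(G_j+\lambda)^{-1}X_j,X_j\rangle.
\end{equation}
Hence, if $X_j$ is replaced with $X_j'$, the new weight satisfies
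\begin{equation}\label{perturb}
1/q_j'(\lambda)\le 2/q_j(\lambda)+2\|X_j-X_j'\|^2/\lambda.
\end{equation}
Further, $K^j(\lambda)-\lambda(MM^T+\lambda)^{-1}$ is a positive semidefinite contraction of rank
at most one, so
\begin{equation}\label{rankone}
p_i(\lambda)\le K^j_{ii}(\lambda),\qquad\sum_i\bigl(K^j_{ii}(\lambda)-p_i(\lambda)\bigr)\le1.
\end{equation}
Finally, if $x$ is a unit right singular vector for $s_n(M)$, then
\begin{equation}\label{singvec}
q_j(\lambda)\ge x_j^2/2\quad\mbox{whenever }\lambda\ge s_n(M)^2,\ \lambda>0.
\end{equation}

\medskip

Here is the plan. Split the columns of $M=A+B$ into blocks of size about $\beta d$. In
Section~\ref{sec block} we show that, except with probability $e^{-c\beta d}$, a given block is
well separated from the span of the other columns. A union bound then yields Theorem~\ref{indep}.
To avoid the union bound, we show in Section~\ref{sec weights} that an almost null vector cannot
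live on the small fraction of exceptional blocks. The point is that a column with an abnormally
large weight keeps a comparable weight, at a larger $\lambda$, after its moderate entries are
resampled. Thus the probability of an abnormal weight gets multiplied by $\sum_jq_j(\lambda)$
rather than by $n$. Very large entries cannot be resampled in this way; we control them by an
induction on their size which alternates between rows and columns. For bounded $d$ these
estimates leave a bounded number of small singular values, and in Section~\ref{sec square} we
remove them one at a time.

\section{The distance from a block of columns to a subspace}\label{sec block}

\begin{prop}\label{block}
There is a universal $c_{\ref{block}}\in(0,1/4]$ with the following property. Let
$1\le k\le c_{\ref{block}}\beta d$, let $Z$ be an $N\times k$ matrix with independent entries
satisfying $\concf(z_{ij},1)\le1-\beta$, and let $F\subset\R^N$ be a non-random subspace of
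codimension at least $d$. Then with probability at least $1-e^{-c\beta d}$,
$$\dist(Zx,F)\ge 2^{-5}\sqrt{\beta d}\,\|x\|\quad\mbox{for all }x\in\R^k.$$
\end{prop}
\begin{proof}
Let $Z'$ be an independent copy of $Z$. Then $2Z=(Z+Z')+(Z-Z')$ is distributed as
$\widetilde Z=Y+(\sigma_{ij}\varepsilon_{ij})$, where $Y=Z+Z'$, $\sigma_{ij}=|z_{ij}-z_{ij}'|$, and
the signs are independent of $(Z,Z')$. Let $\chi_{ij}=\ind\{\sigma_{ij}\ge1\}$, and let $P$ be the
orthogonal projection onto $F^\perp$. Since $\Exp\chi_{ij}\ge\beta$, Theorem~\ref{selfb} shows
that with probability at least $1-ke^{-\beta d/8}$ we have $\sum_iP_{ii}\chi_{ij}\ge\beta d/2$ for
all $j$. Condition on such $Y$ and $(\sigma_{ij})$.

Let $\Net$ consist of all $y\in(12\sqrt k)^{-1}{\mathbb Z}^k$ with $1/2\le\|y\|^2\le1$. By
comparing volumes, $|\Net|\le C^k$. Fix $y\in\Net$ with support $J$, and condition on the signs
in the columns outside $J$. Let $P_J$ be the orthogonal projection whose kernel is spanned by $F$,
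the columns of $\widetilde Z$ outside $J$, and the columns of $Y$ in $J$. Then $P-P_J$ is a
projection of rank at most $k$, and $P_J\widetilde Zy=V\varepsilon$ is a linear function of the
remaining signs, with
$$VV^T=P_J\,{\rm diag}\Bigl(\sum_j\sigma_{ij}^2y_j^2\Bigr)P_J\succeq
H:=P_J\,{\rm diag}\Bigl(\sum_j\chi_{ij}y_j^2\Bigr)P_J.$$
We have $0\preceq H\preceq\Id$ and $\tr H\ge\|y\|^2(\beta d/2-k)\ge\beta d/8$. Therefore
$\ell_y:=\|\widehat V\|_{HS}\ge\sqrt{\beta d}/4$. Put $T_y=(\Id+VV^T)^{-1/2}P_J$. If $y'$ is
obtained from $y$ by changing the signs of some coordinates, then $T_y\widetilde Zy'$ is
distributed as $\widehat V\varepsilon$. By Theorem~\ref{HW} and the union bound, with probability
at least $1-2(2C)^ke^{-c\beta d}$,
\begin{equation}\label{vertices}
\ell_y/2\le\|T_y\widetilde Zy'\|\le3\ell_y/2\quad\mbox{for all $y\in\Net$ and all such $y'$.}
\end{equation}

Assume \eqref{vertices} and take $x\in S^{k-1}$. Let $J=\{j:|x_j|\ge1/(2\sqrt k)\}$, and round the
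coordinates of $x_J$ towards zero to get a lattice point $y$. Then $\|x_J\|^2\ge3/4$ and
$|x_j-y_j|\le|y_j|/6$ for $j\in J$. So $y\in\Net$, its support is $J$, and $6(x_J-y)$ lies in the
convex hull of the vectors $y'$. As $T_y$ is a contraction vanishing on $F$ and on the columns
outside $J$,
$$\dist(\widetilde Zx,F)\ge\|T_y\widetilde Zx_J\|\ge\ell_y/2-\ell_y/4\ge\sqrt{\beta d}/16.$$
If $c_{\ref{block}}$ is small, the exceptional probabilities add up to at most $e^{-c\beta d}$.
\end{proof}

\section{The distribution of the weights $q_j(\lambda)$}\label{sec weights}

In this section and the next, $M=A+B$ is as in Theorem~\ref{main}, with $\alpha=1$. Moving a
constant from $A$ to $B$, we assume that $0$ is a median of $a_{11}$. We realize the entries as
parts of i.i.d.\ pairs $(a_{ij},U_{ij})$, where $U_{ij}$ is uniform on $(0,1)$ and
$|a_{ij}|=R(U_{ij})$ for a non-increasing function $R$. Fixing or resampling an entry always refers
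to the pair. Note that $R(z)>1$ for $z<\beta$. Set
$$b=12\beta^{-1/4},\qquad\rho=b^{-4},\qquad
\psi_j(w,z)=\Bigl(1+\frac{w}{q_j(wR(z)^2)}\Bigr)^{-2}.$$

\begin{lemma}[Resampling]\label{resample}
Let $0<z<z'\le\rho$, $w\in(0,1]$, $j\le n$ and $I\subset\{1,\dots,N\}$. Let $\P'$ be a law under
which the entries $a_{ij}$, $i\in I$, are independent and conditioned on $U_{ij}>z$, while all
other entries of $A$ are fixed. Then every event $\Ev\subset\{q_j(wR(z')^2)\ge w\}$ satisfies
$$\P'(\Ev)\le Ce^{-c\Gamma}\,\P'(\Ev)^{1/4}\,\Exp'\psi_j(w,z),\quad\mbox{where }\
\Gamma=\int_z^{z'}\sum_{i\in I}K^j_{ii}(wR(\zeta)^2)\,d\zeta.$$
\end{lemma}
\begin{proof}
Put $S=G_j/w+R(z')^2$ and $S_1=G_j/w+R(z)^2$, and let $\sigma$, $\Gamma_0$ be as in
Lemma~\ref{smallball} for $X=X_j$ under $\P'$. By \eqref{schur} and that lemma,
$\P'(\Ev)\le Ce^{-c\Gamma_0}$. Given one copy $\xi$ of a resampled entry, an independent copy $\xi'$
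satisfies $\xi\xi'\le0$, and hence $\sigma\ge|\xi|$, with probability at least $1/2-\rho\ge1/4$.
If $\sigma\ge R(\zeta)\ge R(z')$, then $\sigma^2(S+\sigma^2)^{-1}\succeq\frac12K^j(wR(\zeta)^2)$.
It follows that $\Gamma_0\ge\Gamma/8$.

Let $Y=w+\langle S_1^{-1}X,X\rangle$, so that $\psi_j(w,z)=(1+Y)^{-2}$ and $Y\le1$ on $\Ev$. Let
$X'$ be an independent copy of $X$, with the corresponding $Y'$, and let
$W=\|S_1^{-1/2}(X-X')\|^2$. Since $\sigma\le2R(z)$, we have $S+\sigma^2\preceq5S_1$. So the
independent variables $(X-X')_i^2(S_1^{-1})_{ii}$ are bounded by $4$ and have total mean at most
$5\Gamma_0$. By symmetry and \eqref{khin}, $\Exp'W^4\le C(1+\Gamma_0)^4$. As $Y'\le2Y+2W$,
$$\P'(\Ev)\,\Exp'(1+Y')^4\le\Exp'(3+2W)^4\le C(1+\Gamma_0)^4.$$
By Jensen's inequality, $\P'(\Ev)^{1/2}\le C(1+\Gamma_0)^2\,\Exp'\psi_j(w,z)$. Multiply this by
the inequality $\P'(\Ev)^{1/2}\le Ce^{-c\Gamma_0}\P'(\Ev)^{1/4}$.
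\end{proof}

Define the {\it level} $L_{ij}\in\{0,1,\dots\}$ of an entry by
$\rho^{L_{ij}+1}<U_{ij}\le\rho^{L_{ij}}$, and let $R_t=R(\rho^{t+1})\ge1$. Thus
$\P\{L_{ij}\ge t\}=\rho^t$, and entries of level at most $t$ have modulus at most $R_t$.
Let $d_0=C\beta^{-1}\ln(2/\beta)$ with a large universal $C$. Fix a parameter
$h\ge\max(d,d_0)$ and put, for integers $t\ge0$,
$$D_t=\frac h2\,b^{5t},\qquad m_t=hb^{2t-3},\qquad
\lambda_t=\sup\Bigl\{\lambda\ge0:\sum_jq_j(\lambda)\le D_t\Bigr\}.$$
Write $p_i^t=p_i(\lambda_t)$ and $q_j^t=q_j(\lambda_t)$. For $t\ge1$, both $\sum_ip_i^t$ and
$\sum_jq_j^t$ are at most $2D_t$. By \eqref{rankone}, whatever the value of $X_j$,
\begin{equation}\label{scales}
\tr K^j(\lambda)\le D_t\ \Longrightarrow\ \lambda\le\lambda_t\quad(t\ge0);\qquad
\tr K^j(\lambda_t)\le2D_t\quad(t\ge1).
\end{equation}

Let $\tau(j,w)$ be the largest $s\ge0$ with $\tr K^j(wR_s^2)>D_s$, or $-1$ if there is none.
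It does not depend on $X_j$. Call column $j$ {\it $t$-crowded} if
$\sum_ip_i^t\ind\{L_{ij}>t\}>m_t$. Let $\mu$ be the product of $\P$, the counting measure and the
Lebesgue measure on the set of {\it triples} $(\omega,j,w)$, where $\omega$ is an outcome,
$j\le n$ and $w\in(0,1]$.

Each of these notions has a counterpart for rows, in which $p$ and $q$ are interchanged and $G_j$
is replaced by the Gram matrix $\widetilde M^T\widetilde M$ of $M$ with one row deleted. We keep
the same numbers $\lambda_t$. Relations \eqref{schur}--\eqref{rankone}, \eqref{scales} and
Lemma~\ref{resample} hold for rows as well. For $s\ge0$ and $t\ge1$ define
\begin{align*}
\Psi_s&=\mu\{\tau(j,w)=s,\ q_j(wR_s^2)\ge w\}+\mbox{the same quantity for rows},\\
\Phi_t&=\mu\{j\mbox{ is $t$-crowded},\ q_j^t\ge w\}+\mbox{the same quantity for rows}.
\end{align*}
In the next two proofs we treat columns; the arguments for rows are identical.

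\begin{lemma}\label{psi}
For $s\ge0$ we have $\Psi_s\le\Phi_{s+1}+CD_{s+1}^3\exp(-c\rho hb^s)$.
\end{lemma}
\begin{proof}
Fix $j,w$ and the other columns so that $\tau(j,w)=s$. Then $K=K^j(wR_s^2)$ has trace greater
than $D_s$, and $wR_s^2\le wR_{s+1}^2\le\lambda_{s+1}$ by \eqref{scales}. Condition on
$I=\{i:L_{ij}\le s+1\}$ and on the entries of the column outside $I$, and let
$\Ev=\{q_j(wR_s^2)\ge w\}$.

If $\sum_{i\notin I}K_{ii}>D_s/2$, then \eqref{rankone} gives
$\sum_{i\notin I}p_i^{s+1}>D_s/2-1\ge m_{s+1}$. Since $q_j^{s+1}\ge w$ on $\Ev$, these triples are
counted in $\Phi_{s+1}$. Otherwise apply Lemma~\ref{resample} with $z=\rho^{s+2}$ and
$z'=\rho^{s+1}$. Here $\Gamma\ge\rho^{s+1}D_s/4=\rho hb^s/8$, whence
$$\P'(\Ev)\le C\exp(-c\rho hb^s)\,\Exp'(1+w/q_j^{s+1})^{-2}.$$
Integrate this, using that for every $t$
\begin{equation}\label{total}
\sum_j\int_0^1(1+w/q_j^t)^{-2}\,dw\le\sum_jq_j^t\le 2D_t.
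\end{equation}
The resulting error term is at most the one stated.
\end{proof}

\begin{lemma}\label{phi}
Let $k=\lfloor m_1/6\rfloor$. For $t\ge1$ we have
$$\Phi_t\le\sum_{s>t}\Psi_s+40k^2b^{8(t+1)-kt}
\sum_{r>t}\rho^r\bigl(\rho^rD_r+D_{t+1}m_r+D_r\Phi_r\bigr).$$
\end{lemma}
\begin{proof}
By the choice of $d_0$, $k\ge2$. If $\tau(j,w)=s>t$, then $wR_s^2>\lambda_t$ by \eqref{scales},
so a triple with $q_j^t\ge w$ is counted in $\Psi_s$. Now fix $j,w$ and the other columns so that
$\tau(j,w)\le t$. Let
$$\lambda^*=\sup\{\lambda\ge0:\tr K^j(\lambda)\le2D_t\},\qquad\pi_i=K^j_{ii}(\lambda^*).$$
These numbers do not depend on $X_j$. We have $\lambda_t\le\lambda^*\le\lambda_{t+1}$, and we view
$\pi$ as a measure on the rows, of total mass at most $2D_t$ and with atoms at most $1$.

For an ordered $k$-tuple $T$ of distinct rows and $r>t$, let $\Ev(T,r)$ be the event that
$q_j(\lambda^*)\ge w$ and at least one of the following holds:

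(a) $L_{ij}=r$ for all $i\in T$;

(b) $\min_{i\in T}L_{ij}>t$, $\max_{i\in T}L_{ij}=r$ and $\pi\{i:L_{ij}>r\}\ge2$.

\noindent
Suppose that $j$ is $t$-crowded and $q_j^t\ge w$. Then $q_j(\lambda^*)\ge w$ and
$\pi\{i:L_{ij}>t\}>m_t\ge 6$. Let $r^*$ be the largest integer with $\pi\{i:L_{ij}\ge r^*\}\ge2$.
One of the sets $\{i:L_{ij}=r^*\}$ and $\{i:t<L_{ij}<r^*\}$ has measure at least $m_t/3$, and every
tuple from that set satisfies (a) or (b) for some $r>t$. Hence
\begin{equation}\label{tuples}
\sum_T\Bigl(\prod_{i\in T}\pi_i\Bigr)\sum_{r>t}\ind_{\Ev(T,r)}\ge(m_t/3-k)^k\ge(m_t/6)^k.
\end{equation}

To estimate the probability of $\Ev(T,r)$, fix the entries outside $T$ as well, and suppose that
the event occurs for some values of the entries in $T$. The number
$\lambda'=\max(\lambda^*,wR_r^2)$ satisfies $\tr K^j(\lambda')\le D_r$. By \eqref{scales} and
\eqref{perturb}, {\it all} values of the entries in $T$ with levels at most $r$ give
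$q_j^r\ge q_j(\lambda')\ge w/(10k)$, and such values have probability at least $2^{-k}$.
If $\pi\{i:L_{ij}>r\}\ge2$, then by \eqref{rankone} they also give
$$\nu_j^r:=\sum_ip_i^{t+1}\ind\{L_{ij}>r\}\ge1.$$
The requirements on the levels in $T$ have probability at most $\rho^{2r+(t+1)(k-2)}$ in (a), and
at most $k\rho^{r+(t+1)(k-2)}$ in (b). Thus, given the other columns,
$$\P(\Ev(T,r))\le k2^k\rho^{r+(t+1)(k-2)}\,\Exp\bigl[(\rho^r+\nu_j^r)\ind\{w\le10kq_j^r\}\bigr].$$
Insert this in \eqref{tuples}, integrate over $w$ and sum over $j$. Since
$\sum_T\prod_{i\in T}\pi_i\le(2D_t)^k$ and $24D_t\rho^{t+1}/m_t=12b^{-t-1}\le b^{-t}$, the triples
under consideration have measure at most
$$10k^2b^{8(t+1)-kt}\sum_{r>t}\rho^r\,\Exp\sum_jq_j^r(\rho^r+\nu_j^r).$$
Finally, we change the order of summation, which brings in the crowded rows:
$$\sum_jq_j^r\nu_j^r=\sum_ip_i^{t+1}\sum_jq_j^r\ind\{L_{ij}>r\}
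\le2D_{t+1}m_r+2D_r\sum_ip_i^r\ind\{\mbox{row $i$ is $r$-crowded}\}.$$
The expectation of the last sum is the row part of $\Phi_r$.
\end{proof}

\begin{prop}\label{deloc}
There is a universal $c_{\ref{deloc}}>0$ such that $\theta=\exp(-c_{\ref{deloc}}\rho h)$ satisfies
$\theta\le b^{-2}$, $\Phi_t\le\theta^t$ for $t\ge1$, and $\Psi_s\le2\theta^{s+1}$ for $s\ge0$.
Moreover, if $d\ge d_0$, then for every $\lambda>0$
\begin{equation}\label{spread}
\Exp\sum_{j=1}^n\bigl(q_j(\lambda)-\lambda\bigr)_+\le4\exp(-c_{\ref{deloc}}\rho d).
\end{equation}
\end{prop}
\begin{proof}
If the constant in the definition of $d_0$ is large, then $\ln h$ and $\ln b$ are as small as we
wish compared to $\rho h$. Also $k\ge\rho h$ and $b^s\ge s+1$. So for a small $c_{\ref{deloc}}$ we
have $\theta\le b^{-2}$, the error term in Lemma~\ref{psi} is at most $\theta^{s+1}$, and
$40h^4b^{(26-k)t}\le\theta^t/2$ for all $t\ge1$.

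We use downward induction on $t$. If $m_t>N$, then $\Phi_t=0$. Suppose that $\Phi_r\le\theta^r$
for all $r>t$. Then $\Psi_s\le2\theta^{s+1}$ for $s\ge t$, and the last sum in Lemma~\ref{phi} is
at most
$$\frac h2\sum_{r>t}\bigl(b^{-3r}+hb^{5(t+1)-2r}+b^{-r}\bigr)\le h^2b^{5(t+1)}.$$
Therefore $\Phi_t\le4\theta^{t+2}+40h^4b^{13(t+1)-kt}\le\theta^t$. This proves the bound on
$\Phi_t$, and the bound on $\Psi_s$ follows from Lemma~\ref{psi}.

For \eqref{spread} take $h=d$. The left side equals $\mu\{\lambda\le w\le q_j(\lambda)\}$.
The kernel of $G_j$ has dimension at least $d>D_0$, so $s=\tau(j,w)\ge0$. For the triples in
question, $q_j(wR_s^2)\ge q_j(\lambda)\ge w$. Their measure is thus at most
$\sum_s\Psi_s\le4\theta$.
\end{proof}

\section{Square matrices}\label{sec square}

In this section $N=n$, and $\Theta_k=\sum_{i\le n-k}s_i(M)^{-2}$ for $0\le k\le n$.

\begin{lemma}\label{step}
Let $1\le k\le n$ and $\delta\in(0,1)$. If $\P\{\Theta_k\le n/\delta\}\ge\delta$, then
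$\P\{\Theta_{k-1}\le n/\delta'\}\ge\delta'$, where $\delta'>0$ depends only on $\beta,k,\delta$.
\end{lemma}
\begin{proof}
We will choose parameters $h,z_0,\kappa,\eta,H',\gamma$, in this order, depending only on
$\beta,k,\delta$. Constants implicit in $\lesssim$ may depend on $\beta,k,\delta$ and on the
parameters already chosen, but never on $\gamma$. Let $\Good=\{\Theta_{k-1}\le C_*n\}$, where
$C_*$ is a sufficiently large constant of this kind.

For a column $X=X_j$, let $P=P^j$ be the projection onto the span of eigenvectors for the $k$
smallest eigenvalues of $G_j$. Let $W=W^j$ be the inverse of $G_j$ on the kernel of $P$, extended
by zero; we will only use columns for which it exists. Both are chosen as functions of $G_j$.
Restrict $M$ to the span of $e_j$ and the top $n-k$ right singular vectors of the matrix formed by
the other columns. Computing the trace of the inverse Gram matrix of this restriction, we get
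\begin{equation}\label{addcol}
\Theta_{k-1}\le\tr W+\frac{1+\langle WX,X\rangle}{\|PX\|^2}.
\end{equation}

{\bf 1) Selection of columns.} Let $\lambda=\gamma/n$. We may assume that with probability at least
$\delta/2$ both $\Theta_k\le n/\delta$ and $s_{n-k+1}(M)^2<\lambda$; otherwise the conclusion is
immediate. Fix a singular value decomposition of $M$, with last right and left vectors $x$ and $y$.
Transposing $M$ if necessary, we may assume that with probability at least $\delta/4$ we have in
addition $\sum_{i,j}x_j^2y_i^2\ind\{y_i^2\le x_j^2\}\ge1/2$. Consider such an outcome.

Let $Q$ project onto the top $n-k$ left singular vectors of $M$, and let $T$ be the pseudoinverse
of $QM$. If $x_j\ne0$, then $T_j=T-xe_j^TT/x_j$ has zero $j$-th row and $QMT_j=Q$. Consequently
$$\tr W^j\le\|T_j\|_{HS}^2=\Theta_k+\|T^Te_j\|^2/x_j^2,\qquad
\sum_{j:\,x_j\ne0}x_j^2\tr W^j\le2n/\delta.$$
It follows that the sum of $x_j^2$ over the columns satisfying
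$$\sum_iy_i^2\ind\{y_i^2\le x_j^2\}\ge\frac14,\qquad\tr W^j\le\frac{24n}\delta,\qquad
x_j^2\ge\frac1{12n}$$
is at least $\frac13-\frac1{12}-\frac1{12}=\frac16$. For these columns take all
$w\in[x_j^2/4,x_j^2/2]$. This gives a set of triples of $\mu$-measure at least $\delta/96$.

Let $\gamma\le\delta/2400$. For each selected triple, $q_j(\lambda)\ge w\ge1/(48n)\ge\lambda$ by
\eqref{singvec}. The eigenvalues of $G_j$ are at most $\lambda$ on the range of $P$, because
$G_j\preceq MM^T$, and at least $1/\tr W\ge\lambda$ on its kernel. Together with \eqref{schur},
this yields
\begin{equation}\label{props}
q_j(w)\ge w,\quad\tr W\le24n/\delta,\quad\langle WX,X\rangle\le96n,\quad\|PX\|^2\le96\gamma.
\end{equation}
At most $1/(32w)$ rows have $P_{ii}>32kw$, while the rows with $y_i^2\le4w$ contribute at least
$1/4$ to $\|y\|^2$. So the rows with $P_{ii}\le32kw$ contribute at least $1/8$. Since
$\|y-Py\|^2\le\lambda\tr W\le1/100$ and $(Py)_i^2\le P_{ii}$, the sum of $P_{ii}$ over these rows is
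at least $1/16$. Therefore the set
$$I=\{i:\ P_{ii}\le32kw,\ \ W_{ii}\le768\,\delta^{-1}nP_{ii}\},$$
which is determined by $w$ and $G_j$, satisfies $\sum_{i\in I}P_{ii}\ge1/32$.

{\bf 2) Removal of irregular triples.} Discard the triples with $\tau(j,w)\ge0$ for the parameter
$h$. Then discard those whose column is $t$-crowded, for some $t\ge1$, for the parameter $b^5h$.
In view of $q_j(w)\ge w$ and \eqref{scales}, the former are counted in $\sum_s\Psi_s$ and the latter
in $\sum_t\Phi_t$, for the respective parameters. By Proposition~\ref{deloc}, we can fix $h$ so that
the remaining set $\Tr$ has $\mu(\Tr)\ge\delta/200$. From now on $D_t,m_t,\lambda_t,q_j^t$ refer
to $h$. Passing from $h$ to $b^5h$ turns $\lambda_{t-1}$ into $\lambda_t$. Hence, by
\eqref{rankone} and \eqref{scales}, every triple in $\Tr$ satisfies
\begin{equation}\label{regular}
\int_0^\rho\sum_iK^j_{ii}(wR(\zeta)^2)\ind\{U_{ij}\le\zeta\}\,d\zeta
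\le D_1+\sum_{t\ge2}\rho^t(1+b^5m_{t-1})=:H.
\end{equation}

Fix $t_0\ge1$ such that $z_0=\rho^{t_0+1}\le1/(1600k)$. The set $\Tr$ is covered by its subsets
$\Tr_1,\Tr_2,\Tr_3$ defined by the conditions
\begin{align*}
\Tr_1:&\quad\textstyle\sum_{i\in I}P_{ii}\ind\{U_{ij}>z_0\}\ge1/96;\\
\Tr_2:&\quad\textstyle\sum_{i\in I}P_{ii}\ind\{U_{ij}\le z_0,\ P_{ii}\le\eta\}\ge1/96;\\
\Tr_3:&\quad U_{ij}\le z_0\mbox{ and }P_{ii}>\eta\mbox{ for some }i\in I.
\end{align*}
We will show that each of them has measure at most $\delta/1000+O(\P(\Good))$. This implies
$\P(\Good)\gtrsim1$, as required.

{\bf 3) The set $\Tr_1$.} Fix $j,w$, the other columns, the set $I_1=\{i\in I:U_{ij}>z_0\}$ and the
entries of $X$ outside $I_1$. Let $\P'$ be the conditional law and $\Ev$ the corresponding section of
$\Tr_1$, assumed non-empty. Since $\tau(j,w)=-1$, we have
$\psi_j(w,z_0)\le(1+w/q_j^{t_0})^{-2}$ for all values of $X$. By Lemma~\ref{resample} with $z=z_0$,
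$z'=\rho$, and by \eqref{total}, the sections with $\P'(\Ev)\le\kappa$ contribute at most
$C\kappa^{1/4}D_{t_0}$ to $\mu(\Tr_1)$. Fix $\kappa$ so that this is at most $\delta/1000$.
For the other sections we claim that
\begin{equation}\label{claim}
\Exp'[\ind_\Good\,\psi_j(w,z_0)]\gtrsim1.
\end{equation}
By \eqref{total}, their contribution is then $O(\P(\Good))$.

Let $X'$ be an independent copy of $X$ under $\P'$, $\sigma_i=|(X-X')_i|/2$, and
$\ell^2=\sum_iP_{ii}\sigma_i^2$. Given $X$, each $\sigma_i$ with $i\in I_1$ exceeds $1/2$ with
probability at least $\beta-\rho\ge\beta/2$. So, given $X$, we have $\ell^2\ge\beta/1536$ with
probability at least $\beta/4$. Condition on the unordered pairs of corresponding coordinates of
$X$ and $X'$; then $X=Y+\sum_i\sigma_i\varepsilon_ie_i$ with $Y$ fixed. With probability at least
$\kappa'=\kappa\beta/8$, the pairs are such that $\ell\gtrsim1$ and \eqref{props} holds with
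$\P_\varepsilon$-probability at least $\kappa'$. Fix such pairs.

If $E\succeq0$ and $\P_\varepsilon\{\langle EX,X\rangle\le a\}\ge\kappa'$, then Markov's inequality
for $\langle E(X-Y),X-Y\rangle$ gives $\langle EY,Y\rangle\le2a+4\sum_i\sigma_i^2E_{ii}/\kappa'$.
Hence $\Exp_\varepsilon\langle EX,X\rangle\lesssim a+\sum_i\sigma_i^2E_{ii}$. Apply this to $E=W$,
using the definition of $I$, and to $E=K^j(wR_{t_0}^2)/R_{t_0}^2$, using $\sigma_i\le R_{t_0}$ and
$\tau(j,w)=-1$. We obtain
$$\Exp_\varepsilon\langle WX,X\rangle\lesssim n\ell^2,\qquad
\Exp_\varepsilon\bigl[w/q_j(wR_{t_0}^2)\bigr]\lesssim1.$$
On the other hand, \eqref{khin} and the Paley--Zygmund inequality give
$\P_\varepsilon\{\|PX\|^2\ge\ell^2/2\}\ge c$. Now \eqref{claim} follows from Markov's inequality
and \eqref{addcol}.

{\bf 4) The cost of one large entry.} Put
$\Lambda_j(w,z)=\int_z^\rho\tr K^j(wR(\zeta)^2)\,d\zeta$. The function
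$f(z)=\sum_jq_j(wR(z)^2)$ satisfies $\sum_j\psi_j(w,z)\le f(z)/w$ and
$\Lambda_j(w,z)\ge\int_z^\rho f$. By a change of variables, for every outcome and every
non-increasing $g\ge0$,
\begin{equation}\label{budget}
\sum_j\int_0^\rho g(\Lambda_j(w,z))\,\psi_j(w,z)\,dz\le\frac1w\int_0^\infty g.
\end{equation}

Fix $j,w$, the other columns and a row $i$, and let $\P_j,\Exp_j$ refer to the randomness of $X_j$.
Let $\Ev$ be an event contained in the section of $\Tr$. Condition on $U_{ij}=z\le z_0$, on the set
$\{i':U_{i'j}\le z\}$ and on the entries in this set, and call the resulting law $\P'$.
If $\P'(\Ev)>0$, then by \eqref{regular} Lemma~\ref{resample} applies with $z'=\rho$ and
$\Gamma\ge\Lambda_j(w,z)-H$. Further, by \eqref{perturb}, replacing $a_{ij}$ with any value of
modulus at most $R(z)$ changes $\psi_j(w,z)$ by a factor of at most $81$, and such values have
probability at least $1/2$. Thus, if $\P'(\Ev)\le\vartheta$ for all these conditionings, then
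\begin{equation}\label{oneentry}
\P_j(\Ev\mid U_{ij}=z)\lesssim\vartheta^{1/4}e^{-c\Lambda_j(w,z)}\,\Exp_j\psi_j(w,z).
\end{equation}

{\bf 5) The set $\Tr_2$.} Let $\eta\le1/400$, $\eta_w=\min(\eta,32kw)$ and
$I_2=\{i\in I:P_{ii}\le\eta\}$. For $i\in I_2$, let $\Ev_i$ be the part of the section of $\Tr_2$ where
$$\sum_{i'\in I_2}P_{i'i'}\ind\{U_{ij}<U_{i'j}\le z_0\}\ge1/400.$$
Ordering the rows according to $U_{ij}$, we see that
$\sum_{i\in I_2}P_{ii}\ind_{\Ev_i}\ge\frac1{96}-\frac2{400}\ge\frac1{200}$ almost everywhere on $\Tr_2$.
Under $\P'$, the displayed sum has independent terms bounded by $\eta_w$, of total mean at most
$kz_0\le1/1600$. The exponential Markov inequality gives $\P'(\Ev_i)\le\exp(-1/(800\eta_w))$.
By \eqref{oneentry}, \eqref{budget} and $\tr P=k$,
$$\mu(\Tr_2)\lesssim\int_0^1\exp\Bigl(-\frac1{3200\,\eta_w}\Bigr)\frac{dw}w.$$
The integral tends to zero with $\eta$. Fix $\eta$ so that $\mu(\Tr_2)\le\delta/1000$.

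{\bf 6) The set $\Tr_3$.} Here $w\ge\eta/(32k)$, and there are at most $k/\eta$ rows with
$P_{ii}>\eta$. By \eqref{oneentry} with $\vartheta=1$ and \eqref{budget}, the triples for which such a
row has $U_{ij}\le z_0$ and $\Lambda_j(w,U_{ij})>H'$ have measure $O(e^{-cH'/2})$. Fix $H'$ so that
this is at most $\delta/1000$, and then fix $\gamma=\min(\delta/2400,\eta/384)$.

Take a row $i$ with $P_{ii}>\eta$ and $z\le z_0$, and fix all entries except $a_{ij}$. Suppose that
\eqref{props} holds for some value $a$ of this entry with $|a|=R(z)$. With probability at least
$\beta/2$ we have $|a_{ij}|\le R(z)$ and $\Delta=|a_{ij}-a|>1$. In that case
$$\|PX\|\ge\Delta\sqrt\eta/2,\qquad\langle WX,X\rangle\lesssim n\Delta^2,\qquad
q_j(wR(z)^2)\ge w/10,$$
the last inequality by \eqref{perturb}. So $\Good$ occurs by \eqref{addcol}, and
$\psi_j(w,z)\ge1/121$. Consequently, the section $\Ev$ of $\Tr$ satisfies
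$$\P_j(\Ev\mid U_{ij}=z)\lesssim\Exp_j[\ind_\Good\,\psi_j(w,z)].$$
Integrate over those $z\le z_0$ with $\Lambda_j(w,z)\le H'$, and apply \eqref{budget} with
$g=\ind_{[0,H']}$. This shows that the rest of $\Tr_3$ has measure $O(\P(\Good))$.
\end{proof}

\begin{prop}\label{square}
If $N=n$, then $\P\{\sum_{i\le n}s_i(M)^{-2}\le n/\delta_{\ref{square}}\}\ge\delta_{\ref{square}}$,
where $\delta_{\ref{square}}>0$ depends only on $\beta$.
\end{prop}
\begin{proof}
Let $k=\min(n,\lceil d_0\rceil)$. We first check that $\P\{\Theta_k\le4n\}\ge1/2$. This is trivial
if $k=n$. Otherwise apply \eqref{spread} with $\lambda=1/(4n)$ to the matrix $\widetilde M$ formed by
the first $n-k$ columns. The right side of \eqref{spread} is at most $4b^{-2}\le1/36$, so with
probability at least $1/2$ the column weights of $\widetilde M$ add up to at most $1/2$. That is,
$\sum_i\lambda/(s_i(\widetilde M)^2+\lambda)\le1/2$. Then $s_i(\widetilde M)^2\ge\lambda$ for all $i$,
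and $\Theta_k\le\sum_is_i(\widetilde M)^{-2}\le1/\lambda$. Now apply Lemma~\ref{step} $k$ times,
starting with $\delta=1/4$.
\end{proof}

\section{Decomposition into blocks and proofs of Theorems~\ref{main} and~\ref{indep}}

By scaling, we take $\alpha=1$. Let $M$ be the matrix $A+B$ of Theorem~\ref{main} or the matrix $A$
of Theorem~\ref{indep}, and suppose that $k=\lfloor c_{\ref{block}}\beta d\rfloor\ge1$. Partition the
columns into $\lceil n/k\rceil\le2N/k$ blocks of size at most $k$. Call a block $J$ {\it good} if
$$\|Mx\|\ge2^{-5}\sqrt{\beta d}\,\|x_J\|\quad\mbox{for all }x\in\R^n,$$
and let $J_0$ be the union of the other blocks. Apply Proposition~\ref{block} conditionally on the
columns outside $J$, with $F$ their span. It shows that each block is good with probability at least
$1-e^{-c\beta d}$, so $\Exp|J_0|\le ne^{-c\beta d}$. Put $\lambda=2^{-13}\beta dk/N$; then
$\sqrt\lambda\ge c\beta(\sqrt N-\sqrt{n-1})$. Summing over the good blocks, we get
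\begin{equation}\label{badmass}
x\in S^{n-1},\ \ \|Mx\|^2\le\lambda\quad\Longrightarrow\quad\|x_{J_0}\|^2\ge3/4.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{indep}]
If $c_{\ref{block}}\beta d<1$, the asserted bound exceeds one for small $c$. Otherwise
\eqref{badmass} gives $\P\{s_n(M)^2\le\lambda\}\le\P\{J_0\ne\emptyset\}\le ne^{-c\beta d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $d_1=C\beta^{-1}\ln(2/\beta)\ge d_0$ with a large $C$. We distinguish two cases.

{\bf 1)} $d\ge d_1$. By \eqref{spread}, the inequality $\sum_j(q_j(\lambda)-\lambda)_+\le1/4$ holds
with probability at least $1-16e^{-c\beta d}$. Suppose that it holds and that $s_n(M)^2\le\lambda$,
and let $x$ be a corresponding unit singular vector. By \eqref{badmass} and \eqref{singvec},
$$\frac34\le\|x_{J_0}\|^2\le2\sum_{j\in J_0}q_j(\lambda)\le\frac12+2\lambda|J_0|,$$
so $|J_0|\ge1/(8\lambda)$. The latter event has probability at most
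$8\lambda ne^{-c\beta d}\le d^2e^{-c\beta d}$. Since $d\ge d_1$,
$$\P\{s_n(M)^2\le\lambda\}\le(16+d^2)e^{-c\beta d}\le e^{-c\beta d/2}.$$
This is the required estimate, with $u$ and $v$ proportional to $\beta$.

{\bf 2)} $d<d_1$. Deleting rows does not increase $s_n$. Proposition~\ref{square}, applied to the
first $n$ rows, gives $s_n(M)\ge\sqrt{\delta_{\ref{square}}/N}$ with probability at least
$\delta_{\ref{square}}$. So the estimate holds whenever $u\le\sqrt{\delta_{\ref{square}}}/d_1$ and
$v\le\delta_{\ref{square}}/d_1$.
\end{proof}

\end{document}
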